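\documentclass{amsart}
\usepackage{fullpage}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newcommand{\CC}{\mathbb{C}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\bS}{\mathbb{S}}
\newcommand{\gl}{\mathfrak{gl}}
\newcommand{\pp}{\mathfrak{p}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\sA}{\mathsf{A}}
\newcommand{\sM}{\mathsf{M}}
\newcommand{\sP}{\mathsf{P}}
\newcommand{\ii}{\mathrm{i}}
\newcommand{\ev}{\mathrm{ev}}
\newcommand{\red}{\mathrm{red}}
\newcommand{\vir}{\mathrm{vir}}
\newcommand{\Mbar}{\overline{M}_{0,2}}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Tor}{Tor}
\DeclareMathOper{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Res}{Res}
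\DeclareMathOperator{\length}{length}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem*{otheorem}{Theorem}
\theoremstyle{definition}
\newtheorem{definition}{Definition}[section]
\theoremstyle{remark}
\newtheorem{example}{Example}[section]

\begin{document}
\title{Shapovalov determinants and rational curves in symplectic resolutions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Central reductions of semisimple enveloping algebras and of infinitesimal Cherednik algebras are examples of quantized conical symplectic resolutions. For every such resolution on which a Hamiltonian torus acts with finitely many fixed points, we prove a Jantzen sum formula and compute the Shapovalov determinants, up to a fixed finite set of irreducible factors. The exponents are given by genus zero Gopakumar--Vafa invariants. For the same resolutions we prove Okounkov's conjecture on quantum multiplication by divisors, and we show that the geometric category $\cO$ with period $\lambda$ is semisimple exactly when the quantum connection is regular at $e^{2\pi\ii\lambda}$.
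\end{abstract}
\maketitle

\section*{Introduction}

Our purpose is to find the Shapovalov determinant and the Jantzen sum formula for quantized symplectic resolutions. For Lie algebras these formulas are classical (\cite{Sh}, \cite{Ja}, \cite{KK}); they decide which Verma modules are irreducible and which lie in the same block. Ding and Tsymbaliuk \cite{DT} found the determinant for the infinitesimal Cherednik algebras $H_\zeta(\gl_l)$ and used it to classify finite dimensional representations. By \cite{LT}, their algebras belong to a much larger family. Every conical symplectic resolution $X$ has quantizations $\cA_\lambda$, with $\lambda\in H^2(X,\CC)$. When a Hamiltonian torus acts with finitely many fixed points, each fixed point $x$ gives a Verma module $M_\lambda(x)$ \cite{BLPW}. In this generality there is no PBW basis and no Weyl group permuting the Verma modules, and we know of no earlier general formula. We show that the missing data are the rational curves in $X$:
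\[
\sum_{i>0}[M_\lambda(x)^i]=\sum_{\alpha:\ \langle\lambda,\alpha\rangle\in\ZZ}\ \sum_{y}\ m_{xy}(\alpha)\,[M_\lambda(y)].
\]
Here $M_\lambda(x)^i$ is the Jantzen filtration, $y$ runs over the fixed points of lower highest weight, and the integer $m_{xy}(\alpha)$ is a virtual count of rational curves of class $\alpha$ through $x$ and $y$, with multiple covers removed.

In Section \ref{section:shap} we prove this formula at all but finitely many points of every line with ample direction, and we deduce the determinant. Exceptional points do occur, and we do not determine the orders of vanishing there. The proof uses a formula for $m_{xy}(\alpha)$ in classical equivariant $K$-theory, which we establish in Section \ref{section:curves}. Section \ref{section:quantum} has two applications. First, we prove Okounkov's conjecture on the form of quantum multiplication by divisors (\cite{Ok}, see also \cite{KMP}) whenever the fixed locus is finite. It had been verified family by family: for Hilbert schemes \cite{OP}, Springer resolutions \cite{BMO}, hypertoric varieties \cite{MS}, quiver varieties \cite{MO} and affine Grassmannian slices \cite{Da}. Second, for every $\lambda$ we read off the blocks of the geometric category $\cO$ from the poles of the quantum connection. Bezrukavnikov and Okounkov predicted that these poles match the special parameters of the quantization (see \cite{ABM}, \cite{Ok}). We do not address their finer conjecture about monodromy.

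Several of our tools are borrowed. Andersen and Kulkarni \cite{AK} derived sum formulas for algebraic groups from Euler characteristics of torsion $\Ext$ groups. Degenerations of attracting cells, unbroken curves and shift operators are used as in \cite{OP} and \cite{MO}. Our residue computation is related in spirit to the pole cancellation of \cite{AO} and to the use of fixed loci of finite subgroups in \cite{KSm}.

\section{Basic Definitions}

Let $\phi:X\to Y$ be a conical symplectic resolution \cite{BPW}. Thus $(X,\omega)$ is a smooth connected symplectic variety of dimension $2n$, the map to $Y=\mathrm{Spec}\,\CC[X]$ is projective and birational, and a group $\bS=\CC^\times$ contracts $Y$ to a point $o$, with $\omega$ homogeneous of positive degree. We exclude the trivial case $X=Y$. Let $T=\CC^\times$ act on $X$, preserving $\omega$ and commuting with $\bS$, \emph{with $X^T$ finite}. If a larger torus is given, take a generic cocharacter. The word \emph{weight} refers to $T$: a function has weight $k$ if $f(z^{-1}p)=z^kf(p)$.

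For $x\in X^T$, let $\pm w_1(x),\ldots,\pm w_n(x)$ be the tangent weights, with $w_i(x)>0$. Put
\[
\rho_x=\frac12\sum_i w_i(x),\qquad e_x=\prod_i w_i(x),\qquad P_x(z)=\prod_i(1-z^{w_i(x)}),\qquad \sum_{k\in\ZZ}\tau_x(k)z^k=\frac1{P_x(z)},
\]
where $\tau_x(k)=0$ for $k<0$. After composing the action with $z\mapsto z^2$, we may and do assume that all $\rho_x$ are integers. Let $a$ be the equivariant parameter of $T$, and let $\pp=H^2(X,\CC)$. An equivariant lift of $\lambda\in\pp$ restricts to $\lambda_xa$ at $x$. We define $\beta_{xy}\in H_2(X,\QQ)$ by $\langle\lambda,\beta_{xy}\rangle=\lambda_x-\lambda_y$. We fix the class $\eta\in\pp$ of an ample line bundle.

A superscript $+$ (respectively $-$) denotes the set of points $p$ for which $zp$ has a limit as $z\to0$ (respectively $z\to\infty$). We have $X^\pm=\phi^{-1}(Y^\pm)$ and $Y^+\cap Y^-=Y^T=\{o\}$. Consequently, the cohomology of an equivariant coherent sheaf supported on $X^+$ or $Y^+$ has finite dimensional weight spaces, which vanish in large weights.

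\subsection{Quantizations}
We use the following facts (\cite{BK}, \cite{Lo}, and \cite{BPW}, Sections 2 and 3). The universal Poisson deformation $\cX_\pp\to\pp$ of $X$ is projective over its affinization, and its structure sheaf has no higher cohomology. Its fibers over $\CC^\times\eta$ are affine. It has a canonical quantization $\cQ_\pp$ over $\CC[\pp][[\hbar]]$, with a $\CC[\pp]$-linear anti-involution $*$ that negates $\hbar$ and is trivial modulo $\hbar$. All of this is $T\times\bS$-equivariant, with $\hbar$ and $\pp^*$ of the same degree as $\omega$. There is a section $h=h^*$ of that degree with $[h,f]=k\hbar f$ for all $f$ of weight $k$.

The homogeneous global sections of $\cQ_\pp$ span a Noetherian algebra $\sA_\pp=\bigoplus_k\sA_\pp^k$, graded by weight. It is free over $\CC[\pp,\hbar]$ with fiber $\CC[Y]$ at the origin. Its fiber at $(\lambda,1)$ is the algebra $\cA_\lambda$. The category $\cO_\lambda$ consists of the finitely generated $\cA_\lambda$-modules on which $\cA_\lambda^{\geq0}$ acts locally finitely.

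The completion of $\cQ_\pp$ at $x\in X^T$ is a formal Weyl algebra on homogeneous generators $\partial_i,\xi_i$ of weights $w_i(x),-w_i(x)$, with $[\partial_i,\xi_i]=\hbar$. Hence $\sA_\pp$ acts on the left Fock module $\CC[\pp,\hbar][\xi]$ and on the right Fock module $\CC[\pp,\hbar][\partial]$. On their vacuum vectors $\sA_\pp^0$ acts by a character $\chi_x:\sA^0_\pp\to\CC[\pp,\hbar]$. The left and right \emph{Verma modules} are
\[
\sA_\pp/(\sA_\pp\sA_\pp^{>0}+\sA_\pp\ker\chi_x),\qquad \sA_\pp/(\sA_\pp^{<0}\sA_\pp+\ker\chi_x\cdot\sA_\pp),
\]
with generators in weight $0$. Let $M_\lambda(x)$ be the fiber of the first at $(\lambda,1)$, let $L_\lambda(x)$ be its simple quotient, and let $h_x(\lambda)$ be the value of $\chi_x(h)$ there. Then
\begin{equation}\label{eq:hw}
h_x(\lambda)-h_y(\lambda)=\langle\lambda,\beta_{xy}\rangle-\rho_x+\rho_y.
\end{equation}
We recall the reason. Near $x$ we have $h=\mu_x-\frac12\sum w_i(x)(\partial_i\xi_i+\xi_i\partial_i)$ for a linear form $\mu_x\in\CC[\pp,\hbar]$. So $h$ acts by $\mu_x-\hbar\rho_x$ on a highest weight vacuum and by $\mu_x+\hbar\rho_x$ on a lowest weight vacuum. Since $*$ exchanges these two characters, $\mu_x$ does not involve $\hbar$. It is therefore the value of the classical moment map. The symplectic form and the moment map together represent an equivariant lift of the period, which gives \eqref{eq:hw}. (Periods are normalized so that for a cotangent bundle, $\cA_\lambda$ consists of differential operators twisted by $\lambda$ plus half the canonical class.)

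\subsection{Curve counts}
Let $b$ be the equivariant parameter of $\bS$, scaled so that two tangent weights paired by $\omega$ add up to $b$. Curve classes are taken in $H_2(X,\QQ)$. For $\beta\neq0$, the space of stable maps has a reduced class of dimension $2n$, with $[\Mbar(X,\beta)]^{\vir}=b\,[\Mbar(X,\beta)]^{\red}$ (\cite{BMO}; \cite{MO}, Chapter 7). It defines an operator
\[
C_\beta(\gamma)=\ev_{2*}\left(\ev_1^*\gamma\cap[\Mbar(X,\beta)]^{\red}\right)
\]
on equivariant cohomology. In the basis $\{[x]/e_x\}$ of $H_T^*(X)[a^{-1}]$, its matrix is symmetric, with entries
\begin{equation}\label{eq:g}
g_{xy}(\beta)=\frac{(-1)^n}{e_xe_ya^{2n}}\int_{[\Mbar(X,\beta)]^{\red}}\ev_1^*[x]\,\ev_2^*[y]\ \in\QQ.
\end{equation}

\begin{definition}
Define operators $\Omega_\alpha$ by the multiple cover formula $C_\beta=\sum_{k\geq1}\frac1k\Omega_{\beta/k}$, where $C_\alpha=\Omega_\alpha=0$ unless $\alpha$ is a nonzero effective class. The \emph{Gopakumar--Vafa invariants} $m_{xy}(\alpha)$ are the matrix entries of $\Omega_\alpha$ in the above basis. For $x\neq y$, put
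\[
N_{xy}(\lambda)=\sum_{\alpha:\ \langle\lambda,\alpha\rangle\in\ZZ}m_{xy}(\alpha).
\]
\end{definition}

\subsection{Attracting cells}
Let $\cX\to\mathbb{A}^1$ be the restriction of $\cX_\pp$ to the line $\{t\eta\}$. Then $\cX^T=X^T\times\mathbb{A}^1$, and the function $t$ has character $e^{-b}$. Over $t\neq0$ the family is affine. There the attracting cells of the fixed sections are closed, smooth and pairwise disjoint, and the same holds for the repelling cells.

A \emph{model} for $x$ is a $T\times\bS$-equivariant coherent sheaf $\cG_x$, supported on $\cX^+$, which over $t\neq0$ is the structure sheaf of the attracting cell of $x$. For example, one may use the closure of that cell. At $b=0$, the character $\cG_x|_y$ of the derived fiber at $(y,0)$ equals that of the derived fiber at $(y,1)$. So we can write
\begin{equation}\label{eq:F}
\cG_x|_x=P_x(z)+O(b),\qquad \cG_x|_y=b\,P_y(z)F_{xy}(z)+O(b^2)\quad(y\neq x).
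\end{equation}
This defines rational functions $F_{xy}$. The derived restriction of $\cG_x$ to $y\times\mathbb{A}^1$ has finite dimensional cohomology, and $P_yF_{xy}$ is its Euler character. Thus $P_yF_{xy}\in\ZZ[z^{\pm1}]$.

\section{Shapovalov Form}
\label{section:shap}

\begin{definition}
The \emph{Shapovalov form} $S_{x,k}:\sA_\pp^k\times\sA_\pp^{-k}\to\CC[\pp]$ sends $(f,f')$ to $\chi_x(ff')|_{\hbar=1}$. It factors through the Fock modules, so its rank is at most $\tau_x(k)$. We write $\det S_{x,k}$ for the greatest common divisor of its minors of size $\tau_x(k)$.
\end{definition}

When the weight spaces of the Verma modules are free, this is the usual determinant.

Fix $\lambda_0\in\pp$. Pulling back along $(t,\hbar)\mapsto(t\eta+\hbar\lambda_0,\hbar)$ gives a quantization $\cQ$ of $\cX$, an algebra $\sA$ over $\Lambda=\CC[t,\hbar]$, and left and right Verma modules $\sM(x)$ and $\sM'(x)$. For $c\in\CC$, put $\lambda=\lambda_0+c\eta$ and $R=\CC[t]_{(t-c)}$. A subscript $R$ means that we set $\hbar=1$ and localize; this operation is exact on $\bS$-graded modules. Let $M_R^\vee(x)$ be the graded $R$-dual of $M_R'(x)$, and let $M_\lambda^\vee(x)$ be its fiber at $t=c$. The Shapovalov form gives a map $S:M_R(x)\to M_R^\vee(x)$. The term $M_\lambda(x)^i$ of the \emph{Jantzen filtration} is the image of $S^{-1}((t-c)^iM_R^\vee(x))$ in $M_\lambda(x)$.

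Our formulas rely on Theorem \ref{theorem:curves}, which is proved in the next section. It says that for $x\neq y$ the numbers $m_{xy}(\alpha)$ are integers, almost all zero, and zero unless $\alpha=\pm\beta_{xy}/d$ for a positive integer $d$. It also says that for any model
\begin{equation}\label{eq:main}
F_{xy}(z)\equiv z^{\rho_x-\rho_y}\sum_{d\geq1}\frac{m_{xy}(\beta_{xy}/d)}{1-z^d}\pmod{\QQ[z^{\pm1}]}.
\end{equation}
We put $m_{xy}^d=m_{xy}(\beta_{xy}/d)+m_{xy}(-\beta_{xy}/d)$. At most one summand is nonzero, and both vanish if $\langle\eta,\beta_{xy}\rangle=0$.

\begin{theorem}
\label{theorem:jantzen}
Let $\lambda_0\in\pp$ be arbitrary. For all but finitely many $\lambda\in\lambda_0+\CC\eta$, the classes $[M_\lambda(x)]$ form a basis of $K_0(\cO_\lambda)$, and
\[
\sum_{i>0}[M_\lambda(x)^i]=\sum_{y:\ h_x(\lambda)-h_y(\lambda)\in\ZZ_{>0}}N_{xy}(\lambda)\,[M_\lambda(y)].
\]
In particular, $M_\lambda(x)$ is irreducible if and only if all coefficients on the right vanish.
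\end{theorem}

\begin{theorem}
\label{theorem:det}
There is a nonzero $f\in\CC[\pp]$, independent of $x$ and $k$, such that up to a unit of $\CC[\pp][f^{-1}]$,
\[
\det S_{x,k}(\lambda)=\prod_{y\neq x}\ \prod_{d\geq1}\ \prod_{j\geq1}\left(\langle\lambda,\beta_{xy}\rangle-jd\right)^{m_{xy}^d\,\tau_y(k-jd+\rho_x-\rho_y)}.
\]
\end{theorem}

We start with the generic behavior of Verma modules. The following lemma is essentially contained in Section 5 of \cite{BLPW} and in Losev's appendix to that paper. Fix $r=4n+2+|X^T|$. For $x\neq y$, let $E^i_k$ be the component of weight $-k$ in $\Ext^i_\sA(\sM(y),\sM(x))|_{\hbar=1}$.

\begin{lemma}
\label{lemma:generic}
Each $E_k^i$ is finite dimensional. For all but finitely many $c$, the following hold.
\begin{enumerate}
\item The characters $\chi_x$ identify $\cA_\lambda^0/\sum_{k>0}\cA_\lambda^{-k}\cA_\lambda^k$ with $\CC^{X^T}$.
\item For all $k$, the weight spaces $M_R(x)_{-k}$ and $M_R'(x)_k$ are free of rank $\tau_x(k)$. The map $S$ is injective.
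\item For $i\leq r$, the groups $\Ext^i_{\cA_R}(M_R(y),M_R^\vee(x))$ and $\Ext^i_{\cA_R}(M_R(y),M_\lambda^\vee(x))$ vanish unless $i=0$ and $x=y$. In that case they are $R$ and $\CC$, in weight $0$.
\end{enumerate}
\end{lemma}

\begin{proof}
We localize at the prime $(\hbar)\subset\Lambda$. The residue field is $\CC(t)$, and over this field $\sA$ becomes the coordinate ring of the generic fiber of $\cX$, which is smooth and affine. We use two simple remarks. A finitely generated graded torsion $\Lambda$-module vanishes over $R$ for almost all $c$. A map from a finitely generated $\Lambda_{(\hbar)}$-module to a finite free one is bijective if it is so modulo $\hbar$.

Since $Y^T$ is a point, the graded Nakayama lemma shows that $\sA^0/\sum_{k>0}\sA^{-k}\sA^k$ and all weight spaces of $\sM(x)$ and $\sM'(x)$ are finite over $\Lambda$. Over $\CC(t)$, the first of these is the coordinate ring of the fixed locus. This gives (1).

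Over $\CC(t)$, both $\sM(x)$ and the left Fock module become the coordinate ring of the attracting cell of $x$. So they agree over $\Lambda_{(\hbar)}$. The same holds for $\sM'(x)$, the right Fock module and the repelling cell. This gives the generic ranks. It also gives generic nondegeneracy of $S$, because the Fock modules pair nondegenerately when $\hbar\neq0$. The algebra $\sA|_{\hbar=1}$ has a filtration whose associated graded is a finitely generated commutative $\CC[t]$-algebra. By generic freeness, its Verma modules become free after inverting a single polynomial in $t$. This gives (2).

The derived fiber of $\sM'(x)\otimes^L_\sA\sM(y)$ at $t=\hbar=0$ is a tensor product of complexes supported on $Y^-$ and $Y^+$. Its homology is thus finite dimensional in each degree. The $\bS$-gradings are bounded below, so each $\Tor_i^\sA(\sM'(x),\sM(y))$ is finite over $\Lambda$. In the generic fiber, the repelling cell of $x$ misses the attracting cell of $y\neq x$, and it meets that of $x$ transversally at one point. Hence these $\Tor$ groups are torsion, except that $\Tor_0=\Lambda$ when $x=y$. Now let $\sP\to\sM(y)$ be an equivariant resolution by free modules of finite rank. For almost all $c$, the complex $M_R'(x)\otimes\sP_R$ consists of finite free $R$-modules in each weight. It is exact in degrees $1,\ldots,r$, and its zeroth homology is $R$ or $0$. Dualizing gives (3).

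Finally, let $x\neq y$. Each weight component of $\Hom_\sA(\sP,\sM(x))$ becomes a complex of finite free modules over $\Lambda_{(\hbar)}$. It is exact over $\CC(t)$, since the two attracting cells are disjoint. So $E^i_k$ is a finitely generated torsion $\CC[t]$-module.
\end{proof}

On a $T$-graded $\sA$-module, let $\theta$ act on the component of weight $j$ by $h-j\hbar$. This is a natural $\sA$-linear endomorphism, equal to $\chi_x(h)$ on $\sM(x)$. Therefore the component of weight $-k$ in $\Ext^i_\sA(\sM(y),\sM(x))$ is killed by the linear form
\[
\theta_k=\chi_x(h)-\chi_y(h)-k\hbar,
\]
in which $t$ has coefficient $\langle\eta,\beta_{xy}\rangle$. If this coefficient is nonzero, then $E_k^i$ is supported at the single point of the line where $h_x-h_y=k$.

\begin{lemma}
\label{lemma:euler}
For a suitable choice of models the following holds. If $\langle\eta,\beta_{xy}\rangle\neq0$ and $k\gg0$, then $\sum_{i=0}^r(-1)^i\dim E^i_k$ is the coefficient of $z^{-k}$ in the expansion of $F_{xy}(z)-F_{yx}(z^{-1})$ at $z=\infty$.
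\end{lemma}

We postpone the proof to the Appendix.

\begin{proof}[Proof of Theorem \ref{theorem:jantzen}]
Take $c$ as in Lemma \ref{lemma:generic}. By part (1), the modules $L_\lambda(y)$ are the distinct simple objects of $\cO_\lambda$. Fix $x$ and put $k_y=h_x(\lambda)-h_y(\lambda)$.

Let $\mathcal C$ be the category of graded $\cA_R$-modules whose weight spaces have finite length over $R$ and vanish in large weights, and on which $\theta-h_x(\lambda)$ is locally nilpotent. By part (1), the top weight of a nonzero object is one of the numbers $-k_y$. So all objects have finite length. The simple objects are the $L_\lambda(y)$ with $k_y\in\ZZ$, shifted to have top weight $-k_y$. We shift $M_\lambda(y)$ and $M_\lambda^\vee(y)$ in the same way. Their classes are unitriangular in the classes of the simple objects, which proves the assertion about a basis.

The cokernel $K$ of $S:M_R(x)\to M_R^\vee(x)$ lies in $\mathcal C$. Let $K_i\subset K$ be the kernel of $(t-c)^i$. The map $v\mapsto S^{-1}((t-c)^iv)$ identifies $K_i/K_{i-1}$ with $M_\lambda(x)^i$. Thus
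\[
[K]=\sum_{i>0}[M_\lambda(x)^i].
\]
The kernel and cokernel of $M_\lambda(x)\to M_\lambda^\vee(x)$ are $K_1$ and $K/(t-c)K$, which have the same class. So $[M_\lambda(x)]=[M_\lambda^\vee(x)]$, and likewise for every fixed point.

For $k_y\in\ZZ$ and $V\in\mathcal C$, put $\ell_y^i(V)=\length_R\Ext^i_{\cA_R}(M_R(y),V)_{-k_y}$. By part (3), we have $\ell^i_y(M_\lambda^\vee(y'))=\delta_{i0}\delta_{yy'}$ for $i\leq r$. Suppose that $j$ simple objects have lower top weight than $L_\lambda(y')$. Using the embedding $L_\lambda(y')\subset M_\lambda^\vee(y')$ and induction on $j$, we get $\ell_y^i(L_\lambda(y'))=0$ for $j<i\leq r$. Hence $\ell_y^r$ vanishes on $\mathcal C$. It follows that $\sum_{i<r}(-1)^i\ell_y^i$ is additive, and that it extracts the coefficient of $[M_\lambda(y)]$.

Since $K$ lies in negative weights, only those $y$ with $k_y\in\ZZ_{>0}$ occur in $[K]$. For such $y$, apply $\Ext(M_R(y),-)$ to $0\to M_R(x)\to M_R^\vee(x)\to K\to0$. By part (3), the coefficient of $[M_\lambda(y)]$ in $[K]$ is
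\begin{equation}\label{eq:coef}
-\sum_{i=0}^r(-1)^i\length_R\left(E^i_{k_y}\otimes_{\CC[t]}R\right).
\end{equation}

If $\langle\eta,\beta_{xy}\rangle=0$, then $k_y$ does not depend on $c$. In this case \eqref{eq:coef} vanishes for almost all $c$, and $N_{xy}=0$. Otherwise $k_y$ determines $c$, so after discarding finitely many $c$ we may apply Lemma \ref{lemma:euler} with $k=k_y$. By \eqref{eq:main}, modulo Laurent polynomials,
\[
F_{xy}(z)-F_{yx}(z^{-1})\equiv-z^{\rho_x-\rho_y}\sum_{d\geq1}m_{xy}^d\sum_{j\geq1}z^{-jd}.
\]
So \eqref{eq:coef} is the sum of $m_{xy}^d$ over all $d$ dividing $k_y+\rho_x-\rho_y$. By \eqref{eq:hw} this integer is $\langle\lambda,\beta_{xy}\rangle$, and the sum is $N_{xy}(\lambda)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{theorem:det}]
By Lemma \ref{lemma:generic}(2), $\det S_{x,k}$ does not vanish identically on any line parallel to $\eta$. Consider the countably many prime divisors that occur on either side of the formula, for some $x$ and $k$. Each of them dominates $\pp/\CC\eta$. A very general line parallel to $\eta$ therefore meets all of them and misses their pairwise intersections. It also misses the loci, of codimension at least two, where $\det S_{x,k}$ fails to generate the ideal of minors.

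At a point of this line where Lemma \ref{lemma:generic} and Theorem \ref{theorem:jantzen} apply, $\det S_{x,k}$ vanishes to order
\[
\length_R K_{-k}=\sum_{y:\ k_y\in\ZZ_{>0}}N_{xy}(\lambda)\,\tau_y(k-k_y).
\]
The order of the product is the same sum, with the condition $k_y>0$ replaced by $\langle\lambda,\beta_{xy}\rangle>0$. This replacement matters at only finitely many points. So on our line the ratio of the two sides has its zeros and poles in a finite set independent of $x$ and $k$. Only the finitely many divisors through this set can occur in the ratios.
\end{proof}

\begin{example}
Let $\zeta$ have degree $m\geq2$. By \cite{LT}, the central reductions of $H_\zeta(\gl_l)$ and $H_\zeta(\mathfrak{sp}_{2l})$ are the algebras $\cA_\lambda$ for the resolved Slodowy varieties of the nilpotents $(m,1^l)$ and $(2m,1^{2l})$. These nilpotents are regular in a Levi subalgebra, so the fixed locus is finite and our theorems apply.

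The determinant of \cite{DT} contains nonlinear factors $P(\lambda)-P(\lambda-ke_{ii}^*)$, whose relation to linear factors is as follows. Put $\mu=\lambda+\rho$. Their $P$ is the divided difference at $\mu_1,\ldots,\mu_l$ of a polynomial $W$ of degree $l+m$. Let $\mu_{l+1},\ldots,\mu_{l+m}$ be the roots of the quotient of $W$ on division by $\prod_{i\leq l}(z-\mu_i)$. Then the factor above is a constant multiple of $\prod_{j>l}(\mu_i-\mu_j-k)$.
\end{example}

\section{Counting Rational Curves}
\label{section:curves}

\begin{theorem}
\label{theorem:curves}
Let $x\neq y$. The numbers $m_{xy}(\alpha)$ are integers, and only finitely many are nonzero. They vanish unless $\alpha=\pm\beta_{xy}/d$ for a positive integer $d$. Formula \eqref{eq:main} holds for every model $\cG_x$.
\end{theorem}

The poles of $F_{xy}$ in $\CC^\times$ are roots of unity, and we will identify each residue with a Gromov--Witten invariant. Fix a rational number $s>0$ and put $z_0=e^{2\pi\ii s}\in T$. Let $Z$ be the component of the fixed locus of $z_0$ that contains $y$. It is smooth and symplectic, say of dimension $2n'$. Its tangent weights at $p\in Z^T$ are the $\pm w_i(p)$ with $sw_i(p)\in\ZZ$. Put
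\[
e_p'=\prod_{sw_i(p)\in\ZZ}w_i(p),\qquad \varepsilon_p=\prod_{sw_i(p)\in\ZZ}(-1)^{sw_i(p)},\qquad \Sigma_p=\prod_{sw_i(p)\notin\ZZ}\sin(\pi sw_i(p)).
\]
If $x\in Z$, let $g^Z$ be the invariant \eqref{eq:g} of $Z$, formed with $n'$, $e_x'$ and $e_y'$, and summed over the nonzero classes of $\eta$-degree $s\langle\eta,\beta_{xy}\rangle$.

\subsection{Fixed Curves}
We use virtual localization \cite{GP}. A $T$-fixed stable map is an \emph{unbroken chain} if its domain is a chain of noncontracted rational curves, with the markings at the two ends and opposite tangent weights at each node. We need the following result for $X$ and for $Z$ (\cite{OP}; \cite{MO}, Section 7.3).

\begin{otheorem}
Consider the components of $\Mbar(X,\beta)^T$ on which the markings map to two distinct isolated fixed points. Only the components consisting of unbroken chains contribute to the $T$-equivariant localization of the reduced class.
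\end{otheorem}

\begin{lemma}
\label{lemma:fixed}
We have $g_{xy}(\beta)=0$ unless $\beta\in\QQ\beta_{xy}$. If $x\notin Z$, then $g_{xy}(s\beta_{xy})=0$. If $x\in Z$, then
\[
g_{xy}(s\beta_{xy})=\frac{\Sigma_x}{\Sigma_y}\,g^Z,
\]
and in the integral defining $g^Z$, the cotangent class $\psi$ at the marking over $x$ acts as the scalar $-a/s$.
\end{lemma}

\begin{proof}
Let $f:C\to X$ be an unbroken chain from $x$ to $y$, with tangent weight $w\in\QQ$ at the first marking. Apply the fixed point formula to each component. The terms at the nodes cancel, and we obtain
\begin{equation}\label{eq:chain}
f_*[C]=\frac{\beta_{xy}}w,\qquad \mathrm{ch}\,R\Gamma(C,f^*V)=\frac{V_x}{1-z^{-w}}+\frac{V_y}{1-z^{w}}
\end{equation}
for any equivariant bundle $V$. This proves the first claim. It also shows that both $g_{xy}(s\beta_{xy})$ and $g^Z$ count chains with $w=1/s$.

Let $w=1/s$. In the finite cover of $T$ that acts on $C$, the element $\exp(2\pi\ii s)$ acts trivially on $C$. It has finite order, so it also acts trivially on equivariant deformations of $C$. Hence these maps factor through $Z$, also in families. In particular there are none if $x\notin Z$. The same element has no invariants in the normal bundle $\cN$ of $Z$. So the fixed components for $X$ and for $Z$ coincide, together with their obstruction theories. Their virtual normal bundles differ by $R\Gamma(C,f^*\cN)$.

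For $V=TZ$, the character in \eqref{eq:chain} and its dual add up to $T_xZ+T_yZ$. So its fixed part has rank $0$. Deformations and automorphisms of the marked chain are fixed and contribute $-1$, and reduction contributes $1$. The reduced class of each fixed component therefore has dimension $0$. Thus only the weights of the classes in the integrand matter, which proves the claim about $\psi$.

The weights of $\cN_x$ and $\cN_y$ can be matched in pairs $\nu/s,\nu'/s$ with $\nu-\nu'\in\ZZ$. By \eqref{eq:chain}, such a pair contributes $(a/s)^{\nu-\nu'+1}\Gamma(\nu+1)/\Gamma(\nu')$ to the Euler class of $R\Gamma(C,f^*\cN)$. The weights at each point are symmetric under negation, and
\[
\Gamma(1+\nu)\Gamma(1-\nu)=\frac{\pi\nu}{\sin\pi\nu},\qquad \Gamma(\nu')\Gamma(-\nu')=\frac{-\pi}{\nu'\sin\pi\nu'}.
\]
The Euler class is therefore
\[
(-a^2)^{n-n'}\,\frac{e_xe_y}{e_x'e_y'}\,\frac{\Sigma_y}{\Sigma_x}.
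\]
To pass from the integral for $Z$ to the integral for $X$, we divide by this class and multiply by $e(\cN_x)e(\cN_y)=a^{4(n-n')}(e_xe_y/e_x'e_y')^2$. The formula now follows from \eqref{eq:g}.
\end{proof}

\subsection{Residues}

\begin{proposition}
\label{proposition:residue}
The function $F_{xy}$ has at most a simple pole at $z_0$, and
\[
s\,g_{xy}(s\beta_{xy})=-\Res_{z=z_0}z^{\rho_y-\rho_x}F_{xy}(z)\,\frac{dz}z.
\]
\end{proposition}

\begin{proof}
Since $z_0$ acts trivially on $Z$, the fractional cocharacter $v\mapsto v^s$ of $T$ defines an action of $\CC^\times$ on $Z$. Glue two copies of $Z\times\mathbb{A}^1$ by $(p,v)\mapsto(v^sp,v^{-1})$ to get a bundle $\widetilde Z\to\PP^1$. An extra torus $U=\CC^\times$, with parameter $u$, scales $v$ in the first chart. It acts trivially on the fiber over $0$. On the fiber over $\infty$, the parameter $a$ is replaced by $a'=a+su$.

Along the constant section at $p\in Z^T$, a line of weight $w$ gives the bundle $\cO(-sw)$. So this section has $\eta$-degree $-s\eta_p$. Let $\Delta_p$ be the Euler class of $H^0-H^1$ of its normal bundle. At $b=0$, a pair of weights $\pm w$ contributes $\prod_{j=0}^{sw}(-wa-ju)/\prod_{j=1}^{sw-1}(wa+ju)$. Therefore
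\begin{equation}\label{eq:edge}
\Delta_p|_{b=0}=\varepsilon_p\,(e_p')^2(-aa')^{n'}.
\end{equation}

Let $I(\gamma,\gamma')$ be the generating series of equivariant two-point invariants of $\widetilde Z$ in section classes. Here $\gamma$ and $\gamma'$ are pushed forward from the fibers over $0$ and $\infty$, and a variable $Q$ records the $\eta$-degree. Virtual localization gives the standard factorization of the shift operator (\cite{MO}, Section 8.2; \cite{Ir}):
\begin{equation}\label{eq:shift}
I(\gamma,\gamma')=\sum_{p\in Z^T}Q^{-s\eta_p}\,\frac{(\Psi_u\gamma)|_p\cdot(\Psi_{-u}\gamma')|_p(a')}{\Delta_p},
\end{equation}
where
\[
\Psi_u\gamma=\gamma+\sum_{\beta\neq0}Q^{\langle\eta,\beta\rangle}\,\ev_{2*}\left(\frac{\ev_1^*\gamma}{u-\psi_2}\cap[\Mbar(Z,\beta)]^{\vir}\right).
\]

Let $\widehat H=\prod_i\left(H^{2i}_{T\times\bS}(Z,Z\setminus Z^+)\otimes\CC(u)\right)$. We claim that for $\gamma\in\widehat H$, every coefficient of $I(\gamma,[y])$ lies in $\CC(u)[[a,b]]$. To see this, localize with respect to $U$ only. Over the first chart, a $U$-fixed stable section projects to a single point of $Y$. This point lies in $Y^-$, because the section extends over $\infty$. If the first marking maps to $Z^+$, then the point also lies in $Y^+$, so it is $o$. The curve then lies in the projective subbundle with fiber $Z\cap\phi^{-1}(o)$. So the integrand on the $U$-fixed locus has compact support. Its denominators have nonzero $U$-weights and expand in power series in $a,b$. This proves the claim.

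The evaluation maps for $Z$ are proper, and a connected complete curve that meets $Z^+$ lies in $Z^+$. So $\Psi_u$ acts on $\widehat H[[Q]]$, and it is invertible there. Replacing $\gamma$ by $\Psi_u^{-1}\gamma$ in \eqref{eq:shift}, we find that for every $\gamma\in\widehat H$ the series
\begin{equation}\label{eq:regular}
\sum_{p\in Z^T}Q^{-s\eta_p}\,\frac{\gamma|_p\cdot(\Psi_{-u}[y])|_p(a')}{\Delta_p}
\end{equation}
has coefficients in $\CC(u)[[a,b]]$.

We now choose $\gamma$. The derived restriction of $\cG_x$ to $Z$ is exact off $Z^+$, and it splits according to the eigenvalues of $z_0$. Let $\gamma\in\widehat H$ be the sum of the Chern characters with supports of the summands, each multiplied by its eigenvalue. Then $\gamma|_p$ is the character $\cG_x|_p$ evaluated at $z=z_0e^a$.

No term of \eqref{eq:regular} has a pole along $b=0$, so we may extract the coefficient of $b\,Q^{-s\eta_y}$. By \eqref{eq:F}, $\gamma|_p=O(b)$ for $p\neq x$. Since the virtual classes of $Z$ are $b$ times the reduced ones, $\Psi_{-u}[y]=[y]+O(b)$. So only $p=y$ and $p=x$ contribute. By \eqref{eq:edge}, the contribution of $y$ is
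\[
(a'/a)^{n'}\,\varepsilon_y\,P_y(z_0e^a)\,F_{xy}(z_0e^a).
\]
The point $x$ contributes only if it lies in $Z$. By Lemma \ref{lemma:fixed}, the denominator $-u-\psi$ then becomes $-u+a'/s=a/s$. The contribution of $x$ is therefore
\[
(a'/a)^{n'}\,\varepsilon_x\,P_x(z_0e^a)\,\frac{e_y'}{e_x'}\,\frac{s\,g^Z}a.
\]
The sum of these contributions is regular at $a=0$. For $p\in Z^T$ we have
\[
\varepsilon_pP_p(z_0e^a)=(-a)^{n'}(-2\ii)^{n-n'}\,e_p'\,z_0^{\rho_p}\,\Sigma_p\,(1+O(a)).
\]
Divide the sum by the unit $(a'/a)^{n'}\varepsilon_yP_y(z_0e^a)$ and apply Lemma \ref{lemma:fixed}. Whether or not $x$ lies in $Z$, we find that
\[
F_{xy}(z_0e^a)+z_0^{\rho_x-\rho_y}\,\frac{s\,g_{xy}(s\beta_{xy})}a
\]
is regular at $a=0$, as required.
\end{proof}

\begin{proof}[Proof of Theorem \ref{theorem:curves}]
The function $z^{\rho_y-\rho_x}F_{xy}$ is defined over $\QQ$, and by Proposition \ref{proposition:residue} its residues against $dz/z$ at roots of unity are rational. By Galois conjugation, $s\,g_{xy}(s\beta_{xy})$ depends only on the denominator of $s$. It vanishes for large denominators. By M\"obius inversion there are rational numbers $n_d$, almost all zero, such that
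\[
s\,g_{xy}(s\beta_{xy})=\sum_{d:\ sd\in\ZZ}\frac{n_d}d\qquad\text{for all }s\in\QQ_{>0}.
\]
After division by $s$, this is the multiple cover formula on the ray $\QQ_{>0}\beta_{xy}$. So $m_{xy}(\beta_{xy}/d)=n_d$, and $m_{xy}$ vanishes elsewhere on this ray. Exchanging $x$ and $y$ treats the opposite ray, and Lemma \ref{lemma:fixed} excludes all other classes.

The two sides of \eqref{eq:main} have only simple poles in $\CC^\times$, with equal residues. This proves \eqref{eq:main}. Finally, $F_{xy}\in\ZZ((z))$, so $\sum_{d\mid j}n_d$ is an integer for $j\gg0$. This sum is periodic in $j$, so it is an integer for all $j\geq1$. Hence every $n_d$ is an integer.
\end{proof}

\begin{example}
Let $X=T^*\PP^2$, where $T$ acts on $\CC^3$ with weights $0,2,4$. Label the fixed points $0,1,2$, and let $\alpha$ be the class of a line. Then $\beta_{01}=2\alpha$, $\beta_{02}=4\alpha$ and $(\rho_0,\rho_1,\rho_2)=(3,2,3)$. Near the point $2$, the closure in $\cX$ of the attracting cell of $0$ is cut out by two equations. One has weight $-2$ and the other has character $e^{-b}$. Thus
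\[
F_{02}=\frac{1-z^{-2}}{(1-z^2)(1-z^4)}\equiv\frac1{1-z^4}-\frac1{1-z^2},
\]
so $m_{02}(\alpha)=1$ and $m_{02}(2\alpha)=-1$. Hence $N_{02}(\lambda)=-1$ for $\langle\lambda,\alpha\rangle\in\frac12+\ZZ$, and $N_{02}(\lambda)=0$ otherwise. At $\langle\lambda,\alpha\rangle=\frac12$ we have $h_0=h_1=h_2+2$. There the right side of Theorem \ref{theorem:jantzen} for $x=0$ is $-[M_\lambda(2)]$, which is not the class of a module. So some parameters must be excluded.
\end{example}

\section{The Quantum Connection and Blocks}
\label{section:quantum}

By the divisor equation, quantum multiplication by $D\in H^2_{T\times\bS}(X)$ is $D\cup{}+b\sum_\beta\langle D,\beta\rangle q^\beta C_\beta$. A priori this is only a formal series. Okounkov's conjecture asserts that it has the following form. The statement is sometimes made after a change of signs $q^\beta\mapsto\pm q^\beta$, which does not affect the form, because $\frac q{1+q}=\frac q{1-q}-\frac{2q^2}{1-q^2}$.

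\begin{theorem}
\label{theorem:okounkov}
There is a finite set $\Phi$ of effective classes such that on $H^*_{T\times\bS}(X)$,
\[
D\star{}=D\cup{}+b\sum_{\alpha\in\Phi}\langle D,\alpha\rangle\,\frac{q^\alpha}{1-q^\alpha}\,\Omega_\alpha .
\]
Each $\Omega_\alpha$ is convolution with a rational cycle of dimension $2n$ in $X\times_YX$.
\end{theorem}

\begin{proof}
Each $C_\beta$, and hence each $\Omega_\alpha$, is given by such a cycle. The displayed formula, summed over all $\alpha$, restates the multiple cover formula. By Theorem \ref{theorem:curves}, it remains to prove the following: if a linear combination $\Omega$ of the $C_\beta$ has no off-diagonal entries in the basis $\{[x]/e_x\}$, then it acts by zero on $H^*_{T\times\bS}(X)$.

We have $C_\beta(1)=0$, since this is a cycle of dimension $2n$ in the exceptional locus of $\phi$. All coordinates of $1$ in our basis are nonzero. So the diagonal entries of $\Omega$ vanish as well. The odd cohomology of $X$ vanishes \cite{BPW}, so its equivariant cohomology is free, and $\Omega$ kills $H_T^*(X)$.

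The map $\phi$ is semismall \cite{Ka}. Therefore the convolution algebra of cycles of dimension $2n$ in $X\times_YX$ is semisimple (\cite{CG}, Section 8.9). The two-sided ideal generated by $\Omega$ is then generated by an idempotent. The image of this idempotent in $H^*_{T\times\bS}(X)$ is a graded direct summand that vanishes modulo $b$. So it is zero.
\end{proof}

Thus the poles of the quantum connection on the torus $H^2(X,\ZZ)\otimes\CC^\times$ are those of the form
\[
\Theta=\sum_{\alpha\in\Phi}\Omega_\alpha\,\frac{dq^\alpha}{1-q^\alpha}.
\]
Let $\Theta_{xy}$ denote its matrix entries. We compare these with the geometric category $\cO^{\mathrm g}_{\lambda_0}$, which consists of modules over the quantized structure sheaf of $X$. By translation and localization (\cite{BPW}, Section 5; \cite{BLPW}, Section 3), it is equivalent to $\cO_{\lambda_0+c\eta}$ for all large integers $c$. This equivalence labels its simple objects by $X^T$.

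\begin{theorem}
\label{theorem:blocks}
Let $\lambda_0\in\pp$ be arbitrary, and put $q_0=e^{2\pi\ii\lambda_0}$.
\begin{enumerate}
\item Join two distinct fixed points $x,y$ if $\Theta_{xy}$ has a pole at $q_0$. The blocks of $\cO^{\mathrm g}_{\lambda_0}$ are the connected components of this graph.
\item The category $\cO^{\mathrm g}_{\lambda_0}$ is semisimple if and only if the quantum connection is regular at $q_0$.
\end{enumerate}
\end{theorem}

\begin{proof}
Let $x\neq y$. All classes occurring in $\Theta_{xy}$ are positive multiples of one primitive class $\alpha_0$. So $\Theta_{xy}$ is a form in the single variable $q^{\alpha_0}$. It has at most a simple pole at $q_0$, with residue $-N_{xy}(\lambda_0)$. Take $\lambda=\lambda_0+c\eta$ with $c$ a large integer, so that $N_{xy}(\lambda)=N_{xy}(\lambda_0)$. If this number is nonzero, then $h_x(\lambda)-h_y(\lambda)$ is a nonzero integer, by \eqref{eq:hw} and Theorem \ref{theorem:curves}. Thus $x$ and $y$ are joined exactly when one of the two Verma modules occurs in the sum formula for the other.

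The left side of the sum formula for $x$ belongs to the block of $x$, and the Verma classes are linearly independent. So joined points lie in the same block.

Conversely, every composition factor of $M_\lambda(x)^1$ occurs on the left side of the sum formula. By induction on the highest weight, all composition factors of $M_\lambda(x)$ are labeled by the component of $x$. Lemma \ref{lemma:generic} gives $\Ext^1(M_\lambda(x),M_\lambda^\vee(y))=0$. So if $\Ext^1(L_\lambda(x),L_\lambda(y))\neq0$, then either $L_\lambda(y)$ occurs in $M_\lambda(x)^1$ or $L_\lambda(x)$ occurs in $M_\lambda^\vee(y)/L_\lambda(y)$. The latter module has the same class as $M_\lambda(y)^1$. In both cases $x$ and $y$ are distinct points of one component. This proves (1), and shows that the category is semisimple exactly when the graph has no edges.

By the proof of Theorem \ref{theorem:okounkov}, a linear combination of the $\Omega_\alpha$ is determined by its off-diagonal entries. So $\Theta$ is regular at $q_0$ if and only if all $\Theta_{xy}$ with $x\neq y$ are. This proves (2).
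\end{proof}

\begin{example}
The functions $N_{xy}$ determine the numbers $m_{xy}(\alpha)$ by M\"obius inversion. So the sum formula and quantum multiplication by divisors determine each other. For $X=T^*(G/B)$, both say that $m_{w,ws_\alpha}(\alpha^\vee)=1$ for each positive root $\alpha$, and that all other off-diagonal invariants vanish. In this sense Jantzen's sum formula \cite{Ja} and the theorem of Braverman, Maulik and Okounkov \cite{BMO} are equivalent.
\end{example}

\appendix
\section*{Appendix: Proof of Lemma \ref{lemma:euler}}

The variety $Y$ is singular, so we cannot pass to $\hbar=0$ in an Euler characteristic over $\sA$. We first move the computation to the smooth variety $\cX$.

Coherent $\cQ$-modules are $\hbar$-adically complete, satisfy Nakayama's lemma, and have no higher cohomology on affine open sets (\cite{KS}, Chapter 1). All modules below are equivariant. We compute cohomology with the \v Cech complex of a finite $T$-stable affine cover, so passing to a weight component is exact. The complex $R\Gamma(\cQ)$ is the $\hbar$-adic completion $\widehat\sA$, which is flat over $\sA$. Call a module \emph{small} if it is killed by a nonzero element of $\CC[[\hbar]][t]$. Small modules are closed under subquotients and extensions.

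\emph{Step 1: a coherent $\cQ$-module $\mathcal V$ supported on $X^+\subset\{t=0\}$ is small.} The $\hbar$-torsion of $\mathcal V$ is killed by a power of $\hbar$, so we may assume it is zero. Then $\End(\mathcal V)^T/\hbar$ embeds in $\End(\mathcal V/\hbar\mathcal V)^T$, which is finite dimensional. So the complete module $\End(\mathcal V)^T$ is finite over $\CC[[\hbar]]$. Its element $t$ therefore satisfies a polynomial equation.

\emph{Step 2: the models.} Let $\cM_x$ be the quotient of $\cQ\otimes_\sA\sM(x)$ by its $\hbar$-torsion, and put $\cG_x=\cM_x/\hbar\cM_x$. Let $\sP_x\to\sM(x)$ be an equivariant resolution by free modules of finite rank. The homology of $\sP_x/\hbar$ has weights bounded above, so it is supported on the attracting set. By the proof of Lemma \ref{lemma:generic}, over $t\neq0$ the complex $\sP_x/\hbar$ resolves the coordinate ring of the attracting cell of $x$. By Nakayama's lemma, $\cG_x$ is a model, and the cone of
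\[
\cQ\otimes_\sA\sP_x\longrightarrow\cM_x
\]
has homology sheaves supported on $X^+$. These are small by Step 1. Applying $R\Gamma$, we see that the cone of $\widehat{\sM}(x)\to R\Gamma(\cM_x)$ has small cohomology.

\emph{Step 3: comparison.} Consider the maps
\[
\Hom_\sA(\sP_y,\widehat\sM(x))\longrightarrow R\Hom_\cQ(\cQ\otimes_\sA\sP_y,\cM_x)\longleftarrow R\Hom_\cQ(\cM_y,\cM_x).
\]
By Step 2, both cones have small cohomology in each degree. So one nonzero polynomial $f\in\CC[[\hbar]][t]$ kills the kernels and cokernels on cohomology in all degrees $i\leq r$ and in all weights.

Take the components of weight $-k$ and invert $\hbar$. The cohomology of the two outer complexes is killed by $\theta_k$, since the natural endomorphism $\theta$ is also defined on equivariant $\cQ$-modules. As $\langle\eta,\beta_{xy}\rangle\neq0$, the forms $\theta_k$ generate distinct maximal ideals of $\CC((\hbar))[t]$. For $k\gg0$ the ideal $(\theta_k)$ does not contain $f$. Localizing at it identifies the cohomology of the two outer complexes in degrees $i\leq r$.

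The group $\Ext^i_\sA(\sM(y),\sM(x))_{-k}$ is a finite graded module over $\Lambda/(\theta_k)=\CC[\hbar]$, of rank $\dim E^i_k$. Completion does not change this rank. Hence, for $k\gg0$ and $i\leq r$,
\[
\dim E^i_k=\dim_{\CC((\hbar))}\Ext^i_\cQ(\cM_y,\cM_x)_{-k}[\hbar^{-1}].
\]

\emph{Step 4: reduction modulo $\hbar$.} Since $H^1(\cO_\cX)=H^2(\cO_\cX)=0$, the powers of an ample line bundle lift to equivariant locally free $\cQ$-modules. By Serre vanishing and the smoothness of $\cX$, the module $\cM_y$ has a finite equivariant locally free resolution. So $R\Hom_\cQ(\cM_y,\cM_x)_{-k}$ is represented by a bounded complex of complete torsion-free $\CC[[\hbar]]$-modules, whose reduction is $R\Hom_\cX(\cG_y,\cG_x)_{-k}$.

The supports of $\cG_x$ and $\cG_y$ meet only inside $X^+$. So the reduction has finite dimensional cohomology, which lies in degrees at most $4n+2\leq r$. Our complex is therefore quasi-isomorphic to a finite free complex in these degrees. Its Euler characteristic over $\CC((\hbar))$ equals that of its reduction.

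\emph{Step 5: localization.} By the fixed point formula for $T\times\bS$, the Euler character of $R\Hom_\cX(\cG_y,\cG_x)$ is
\[
\sum_{p\in X^T}\frac{(\cG_y|_p)^\vee\cdot\cG_x|_p}{(1-e^{-b})\sum_j(-1)^j\bigwedge^jT_p^*X},
\]
where the dual inverts $z$ and negates $b$. The $\Ext$ groups are finitely generated modules supported on $Y^+$. So their $T$-character is obtained by setting $b=0$ and expanding at $z=\infty$. The denominator at $p$ is $b\,P_p(z)P_p(z^{-1})+O(b^2)$. By \eqref{eq:F}, the term $p=y$ tends to $F_{xy}(z)$, the term $p=x$ tends to $-F_{yx}(z^{-1})$, and all other terms tend to $0$. This proves the lemma. \qed

\end{document}
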